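\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Facts}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\Rf}{\mathrm{Ref}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\otp}{\mathrm{otp}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\rest}{\mathord{\restriction}}
\newcommand{\gn}[1]{\ulcorner #1\urcorner}

\newenvironment{proof}{\noindent{\bf Proof}: }{\hfill $\Box$\medskip}

\begin{document}
\title{Expandable ranks and transfer between inaccessible cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We settle in the constructible universe the completeness and transfer problems for the quantifier ``there are at least $\kappa$ many'', by treating the remaining case, that of inaccessible cardinals of finite Mahlo degree. We also show, from large cardinals, that transfer between non-Mahlo inaccessible cardinals can fail.
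\end{abstract}

\section{Introduction}

This article answers two old questions on cardinality quantifiers by means of a new construction of end extensions of models of set theory. Let $L(Q)$ be first-order logic with an extra unary quantifier $Q$, and let $\kappa$ be an uncountable cardinal. A \emph{$\kappa$-model} of a set of $L(Q)$-sentences is a structure which satisfies it when $Qx$ is read as ``there are at least $\kappa$ elements $x$''. Let $\Val(\kappa)$ be the set of sentences valid under this reading, and write $\kappa\to\lambda$ if every sentence with a $\kappa$-model has a $\lambda$-model. The study of these logics began with Mostowski~\cite{Mos57}. The \emph{completeness problem} asks whether $\Val(\kappa)$ is recursively enumerable, and the \emph{transfer problem} asks when $\kappa\to\lambda$ holds.

By 1972 the work of Fuhrken, Vaught, Chang, Keisler, Jensen, Schmerl and Shelah had solved both problems under $V=L$, with one exception: the inaccessible cardinals which fail to be $n$-Mahlo for some finite $n$. See Facts~\ref{known} below, the survey~\cite{Sch85}, and also~\cite{Ena01} and~\cite{Sh702}. As far as we know, it has remained open since then, even under $V=L$, whether $\Val(\kappa)$ is recursively enumerable for the first inaccessible cardinal, and whether the first inaccessible transfers to the second. We prove that under $V=L$ the set $\Val(\kappa)$ is recursively enumerable for every uncountable $\kappa$, and that for inaccessible $\kappa$ it depends only on the Mahlo degree. We also prove that a hypothesis beyond ZFC is needed for the transfer theorem.

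Our approach bears some resemblance to an idea of Casanovas and Shelah~\cite{CS19}. They replace saturation by largeness with respect to \emph{expansions}, obtained by enlarging the vocabulary along continuous chains. Unlike saturation, this kind of largeness is compatible with prescribed cofinalities, and the cofinalities in turn forbid certain expansions. Both halves of the idea have loose analogues in this article. Here it is the rank initial segments of a model of set theory that are expandable (Lemma~\ref{expand}). The vocabulary is enlarged once for each Mahlo degree, and the union of a chain of expanded ranks provides the end extension that we need at a regular stage. The negative result comes from the cofinalities of cuts. From Jensen's two-cardinal theorem~\cite{Jen72} we take the use of square sequences to pass limit stages, and from Keisler and Morley~\cite{KM68} the treatment of countable cofinality.

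Section 2 contains the construction, under an explicit combinatorial hypothesis. In Section 3 we verify the hypothesis in $L$, apply the construction to $L(Q)$, and prove the negative result.

All vocabularies are relational, except for some auxiliary constants. Inaccessible means strongly inaccessible. A cardinal is \emph{$0$-Mahlo} if it is inaccessible, and \emph{$(n+1)$-Mahlo} if it is inaccessible and the $n$-Mahlo cardinals are stationary in it. Greek letters are used for true ordinals, and Latin letters for the ordinals of a possibly nonstandard model.

\section{Chains of end extensions}

In this section $\tau$ is a finite vocabulary containing the binary predicates $\in$ and $\lhd$. We fix a recursive list of the $\tau$-formulas in which every formula comes after its subformulas.

\begin{defi}
\begin{enumerate}
\item $\ZFC(\tau)$ is ZFC with separation and replacement for all $\tau$-formulas, together with the axiom that $\lhd$ is a linear ordering of the universe which refines the order of ranks and well-orders every set. It has definable Skolem functions.
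\item $T_0(\tau)$ is $\ZFC(\tau)$, and $T_{n+1}(\tau)$ is $\ZFC(\tau)$ together with the scheme saying that every closed unbounded class of ordinals definable with parameters contains an $n$-Mahlo cardinal.
\item If $M\models\ZFC(\tau)$ and $a$ is an ordinal of $M$, then $M_a$ is the substructure with universe $\{x: M\models x\in V_a\}$. The \emph{cofinality} of $M$ is that of its ordinals. We write $M\preceq_e N$ if $M\preceq N$ and $M_a=N_a$ for every ordinal $a$ of $M$, and $M\prec_e N$ if moreover $M\neq N$.
\item An ordinal $a$ is \emph{correct} in $M$ if $M_a\preceq M$. The formula $\Rf_m(a)$ says that $a>\omega$ is a limit ordinal and the first $m$ formulas are absolute between $V_a$ and the universe.
\item A complete type $p(\overline{x})$ over $M$ is \emph{locally realized} if for every finite set $\Delta$ of formulas and every ordinal $a$ of $M$, some tuple of $M$ satisfies exactly those instances of $\Delta$ over $M_a$ which belong to $p$.
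\end{enumerate}
\end{defi}

By the reflection theorem, each $\Rf_m$ defines a closed unbounded class. An ordinal is correct if and only if it satisfies every $\Rf_m$, so correctness depends only on its type. ZFC proves that if $\kappa$ is $n$-Mahlo, then every expansion of $(V_\kappa,\in)$ with a suitable $\lhd$ satisfies $T_n(\tau)$. We code tuples of parameters by single parameters when convenient. The first two items of the next lemma are well known, see~\cite{Schl80}.

\begin{lemma}\label{basic} Let $M\models\ZFC(\tau)$.
\begin{enumerate}
\item If $M$ is $\omega$-nonstandard, every structure of finite vocabulary which is a set in $M$ is recursively saturated.
\item $M$ is recursively saturated if and only if it is $\omega$-nonstandard and its correct ordinals are cofinal. Hence unions of elementary chains of such models are again recursively saturated.
\item Let $M$ be recursively saturated, $c$ correct and $\overline{z}\in M_c$. If a recursive set of formulas $\Gamma(v,w,\overline{z})$ is realized in $M$ with $v$ an ordinal $\geq c$, then it is realized with $v$ arbitrarily large.
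\item Let $M$ be recursively saturated, let $a<c$ be correct, and let $s\in M$ be a function into the ordinals with least value $c$. Then there are $s'\in M$ with arbitrarily large least value such that $\tp(s'/M_a)=\tp(s/M_a)$.
\item If $N\succeq M$ is the definable closure of $M\cup X$ and every finite tuple from $X$ has a locally realized type over $M$, then $M\preceq_e N$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{1}. Given a finitely satisfiable recursive type, for every standard $k$ the model $M$ says that some element of the structure satisfies its first $k$ formulas. Apply overspill.

\emph{2}. From left to right, use the reflection theorem. For the converse, apply \emph{1} to some $M_c$ with $c$ correct which contains the parameters of the type.

\emph{3}. Let $\Gamma_0\subseteq\Gamma$ be finite. If the ordinals $v$ with $\exists w\bigwedge\Gamma_0(v,w,\overline{z})$ were bounded, their supremum would be definable from $\overline{z}$ and hence smaller than $c$, which is false. So $\Gamma\cup\{v>b\}$ is finitely satisfiable for every ordinal $b$.

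\emph{4}. Take a correct $e$ with $s\in M_e$, and define in $M$ the set $t$ of all pairs $(\gn{\varphi},z)$ with $z\in V_a$ and $V_e\models\varphi(s,z)$. Then $t\in M_c$. Apply \emph{3} to the set of formulas which say that $v$ is the least value of $w$ and that $\forall z\in V_a\,(\varphi(w,z)\leftrightarrow(\gn{\varphi},z)\in t)$ for each $\varphi$.

\emph{5}. Let $a\in M$ and $y\in N_a$. Write $y=f(\overline{x},z)$, with $f$ a Skolem function, $\overline{x}\in X$ and $z\in M$. Choose $\overline{b}\in M$ which agrees with $\overline{x}$ on the formulas $f(\overline{x},z)\in V_a$ and $f(\overline{x},z)=u$, for all $u\in M_a$. Then $u=f(\overline{b},z)$ belongs to $M_a$, and therefore $y=u$.
\end{proof}

\begin{defi} Let $\gamma$ be an infinite ordinal and $M\models\ZFC(\tau)$.
\begin{enumerate}
\item $M$ is \emph{$\gamma$-wide} if it has ordinals $i_\xi,l_\xi$ for $\xi\leq\gamma$ such that $i_\xi<i_\eta<l_\eta<l_\xi$ whenever $\xi<\eta\leq\gamma$.
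\item A \emph{$\gamma$-step} of $M$ is a recursively saturated $\gamma$-wide model $N\succ_e M$ of countable cofinality and of cardinality $|M|+|\gamma|$.
\end{enumerate}
\end{defi}

\begin{lemma}\label{step} Let $M\models\ZFC(\tau)$ be recursively saturated.
\begin{enumerate}
\item If $M$ has countable cofinality, it has a $\gamma$-step.
\item If $M\prec_e N$, $c$ is correct in $N$ and $x\in N_c\smallsetminus M$, then $M$ has a $\gamma$-step which realizes $\tp(x/M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{1}. We follow the argument of~\cite{KM68}, taking care of correctness. Fix an increasing cofinal sequence $(a_k:k<\omega)$ of limit ordinals of $M$ and a list $(\varphi_k(\overline{x},z):k<\omega)$ in which every formula occurs infinitely often. We choose elements $t_k\in M$ by induction. Say in $M$ that a set $H$ of ordinals is $k$-homogeneous if
\[ \{z\in V_{a_j}:\varphi_j(\overline{x},z)\}=t_j \]
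for all $j<k$ and all increasing tuples $\overline{x}$ from $H$ of the appropriate length. We require that for every $m<\omega$ the following holds in $M$:
\begin{itemize}
\item[$(*)_{k,m}$] for every infinite cardinal $d$ there is a $k$-homogeneous set of size at least $d$, consisting of ordinals above $d$ which satisfy $\Rf_m$.
\end{itemize}
For $k=0$ this follows from reflection. Assume it for $k$, and fix $m$. By the Erd\H{o}s-Rado theorem in $M$, for every $d$ there is a set as in $(*)_{k,m}$ on whose increasing tuples $\{z\in V_{a_k}:\varphi_k(\overline{x},z)\}$ is constant. By replacement, one constant value works for arbitrarily large $d$, and hence for all $d$. The conditions $(*)_{k+1,m}$ get stronger as $m$ grows, so they form a finitely satisfiable recursive type in the variable $t_k$. Let $t_k$ realize it.

Let $X$ be the ordering $(\gamma+1)+(\gamma+1)^*+\omega$. By compactness, some elementary extension of $M$ has an increasing family $(y_i:i\in X)$ of correct ordinals above $M$ such that $\varphi_j(\overline{y},z)\leftrightarrow z\in t_j$ for all $j$, all increasing $\overline{y}$ and all $z\in M_{a_j}$. Let $N$ be the definable closure of $M$ and this family. The homogeneous sets show that the types of the tuples $\overline{y}$ are locally realized, so $M\prec_e N$. An element definable from $M$ and $\overline{y}$ belongs to $N_{y_i}$ for every later $i$. Hence the last $\omega$ members of the family are cofinal in $N$, and $N$ is a $\gamma$-step by item \emph{2} of Lemma~\ref{basic}.

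\emph{2}. The ordinal $c$ lies above $M$, so $M\prec_e N_c$, and $N_c$ is recursively saturated by item \emph{1} of Lemma~\ref{basic}. Choose correct ordinals $c_0<c_1<\cdots$ of $N_c$ with $x\in N_{c_0}$, and let $K$ be the definable closure of $M\cup\{x\}\cup\{c_k:k<\omega\}$. The $c_k$ are correct and cofinal in $K$, and $M\prec_e K$. Apply \emph{1} to $K$.
\end{proof}

A model of uncountable cofinality need not have an elementary end extension. We now enlarge the vocabulary in such a way that the existence of one becomes a first-order property, and therefore passes to unions of chains.

\begin{defi} Let $\tau^+=\tau\cup\{R\}$, where $R$ is a new binary predicate. The $\tau^+$-theory $\Theta$ has the following axioms:
\begin{enumerate}
\item $\forall a\,\exists x\,\forall z\in V_a\bigwedge_{\varphi\in\Delta}(\varphi(x,z)\leftrightarrow R(\gn{\varphi},z))$, for each finite set $\Delta$ of $\tau$-formulas.
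\item $\forall z\,R(\gn{\psi_m},z)$ for each $m<\omega$. Here the $\tau$-formula $\psi_m(x,z)$ says that $x$ is a pair of ordinals $x_0<x_1$ with $z\in V_{x_0}$ and $\Rf_m(x_1)$.
\end{enumerate}
An expansion of $M_c$ to $\tau^+$ is \emph{coded} if $R$ is interpreted by a set of $M$.
\end{defi}

\begin{lemma}\label{expand} Let $M\models\ZFC(\tau)$ be recursively saturated.
\begin{enumerate}
\item If $M$ can be expanded to a model of $\Theta$, then $M$ has a $\gamma$-step.
\item If $M\models T_{n+1}(\tau)$, then for arbitrarily large correct $c$ the model $M_c$ has a coded expansion satisfying $T_n(\tau^+)\cup\Theta$.
\item Let $K\prec_e K'$ be models of $\ZFC(\tau^+)$, with $K'$ recursively saturated and $K'\rest\tau\preceq_e M$. Then for arbitrarily large correct $c$ the model $M_c$ has a coded expansion $K''$ such that $K\prec_e K''$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{1}. By the first group of axioms, $\{\varphi(x,z):R(\gn{\varphi},z)\}$ is a complete locally realized type over $M$. A realization $x=(x_0,x_1)$ generates some $N\succeq_e M$. By the second group, $x_1$ is correct and $x_0\in N_{x_1}\smallsetminus M$. Apply item \emph{2} of Lemma~\ref{step}.

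\emph{2}. By $T_{n+1}(\tau)$ and recursive saturation, $M$ has arbitrarily large correct ordinals $c$ which it regards as $n$-Mahlo. Every coded expansion of such an $M_c$ satisfies $T_n(\tau^+)$. Choose correct $e>d>c$, let $x=(c,d)$, and define in $M$
\[ R=\{(\gn{\varphi},z): z\in V_c \mbox{ and } V_e\models\varphi(x,z)\}. \]
The second group of axioms holds by the choice of $x$. For the first, let $a<c$. In $M$ the element $x$ witnesses the required existential statement, which can be written with the parameters $a$ and $R\cap(\omega\times V_a)$. These belong to $M_c\preceq M$, so there is a witness in $M_c$.

\emph{3}. Choose ordinals $a<b$ above $K$ which are correct in $K'$. They are also correct in $M$. The restriction of $R$ to $K'_a$ is a set $r\in M_b$. Let $\Gamma(v,w,a,r)$ be the recursive set of $\tau$-formulas which say that $v>a$ satisfies every $\Rf_m$, that $w\subseteq V_v\times V_v$, and that $(V_a,r)$ and $(V_v,w)$ agree on each $\tau^+$-formula with parameters in $V_a$. It is realized with $v=b$. By item \emph{3} of Lemma~\ref{basic} it is realized with $v=c$ arbitrarily large, and then $K\preceq_e K'_a\prec_e(M_c,w)$.
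\end{proof}

For the rest of the section $\lambda$ is an inaccessible cardinal and $\Lambda$ is the club of uncountable strong limit cardinals below it.

\begin{defi} A \emph{$k$-square} on $\lambda$ is a sequence of sets $S_\beta$, indexed by the $\beta\in\Lambda$ which are not $k$-Mahlo, such that:
\begin{enumerate}
\item $S_\beta\subseteq\Lambda\cap\beta$ is closed in $\beta$, and it is unbounded if $\cf(\beta)>\omega$.
\item If $\gamma<\beta$ is a limit point of $S_\beta$, then $\gamma$ is not $k$-Mahlo and $S_\gamma=S_\beta\cap\gamma$.
\item If $k=0$ and $S_\beta\neq\emptyset$, then $\otp(S_\beta)\leq\min S_\beta$. If $k>0$, no limit point $\gamma<\beta$ of $S_\beta$ is $(k-1)$-Mahlo.
\end{enumerate}
\end{defi}

\begin{defi}
\begin{enumerate}
\item An \emph{$(n,\tau)$-chain} is a $\prec_e$-increasing sequence $\overline{M}=(M^\gamma:\gamma\in C)$, where $C\subseteq\Lambda$ is nonempty, bounded in $\lambda$ and closed in its supremum, and each $M^\gamma\in V_\lambda$ is a recursively saturated $\gamma$-wide model of $T_n(\tau)$. It is \emph{open} if $C$ has no last element, and then $\sup C$ is its \emph{height}.
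\item Let $\Phi$ be a partial function on open chains. The chain $\overline{M}$ \emph{obeys} $\Phi$ if every $\gamma\in C$ which is a limit point of $C$ is not $n$-Mahlo and satisfies $M^\gamma=\Phi(\overline{M}\rest\gamma)$.
\end{enumerate}
\end{defi}

Obeying $\Phi$ puts no restriction on the successor stages. This freedom is what makes an induction on $n$ possible.

\begin{theorem}\label{rule} Assume that $\lambda$ carries a $k$-square for every $k\leq n$. Then for every $\tau$ there is a function $\Phi$ with the following property: if $\overline{M}$ is an open $(n,\tau)$-chain which obeys $\Phi$ and its height $\beta$ is not $n$-Mahlo, then $\Phi(\overline{M})\in V_\lambda$ is defined and is a $\beta$-step of $\bigcup\overline{M}$.
\end{theorem}
\begin{proof}
We use induction on $n$, for all $\tau$ at once. Fix an $n$-square $(S_\beta)$ and a well-ordering of $V_\lambda$. Every choice below is of the first suitable object in this well-ordering.

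We define $\Phi(\overline{M})$ by recursion on the height $\beta$. Let $C$ be the index set of $\overline{M}$, let $M=\bigcup\overline{M}$, and put $D=C\cap S_\beta$. If $D$ is bounded in $\beta$, then $\beta$ and $M$ have countable cofinality, and $\Phi(\overline{M})$ is given by item \emph{1} of Lemma~\ref{step}. Assume from now on that $D$ is unbounded. We make an auxiliary construction along $D$, whose stage $\gamma$ depends only on $D\cap(\gamma+1)$ and $\overline{M}\rest(\gamma+1)$. If $\gamma<\beta$ is a limit point of $D$, then $D\cap\gamma=C\cap S_\gamma$. Consequently:
\begin{itemize}
\item[$(\dagger)$] the part of the construction below such a $\gamma$ is the construction that was used to define $M^\gamma=\Phi(\overline{M}\rest\gamma)$.
\end{itemize}

\emph{Case 1}. $n=0$.

Let $(\gamma_\xi:\xi<\zeta)$ enumerate $D$ increasingly. Then $\zeta\leq\otp(S_\beta)\leq\gamma_0$. Choose ordinals $i_\xi,l_\xi$ which witness that $M^{\gamma_0}$ is $\gamma_0$-wide, and let $I_\xi$ be the interval $[i_\xi,l_\xi]$ of that model. We choose $s_\xi\in M^{\gamma_\xi}$ for $\xi<\zeta$ so that, with $a_\xi=s_\xi(i_\xi)$:
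\begin{enumerate}
\item[(a)] $s_\xi$ is a strictly increasing function on $I_\xi$ whose values are correct ordinals above $l_0$.
\item[(b)] If $\xi<\eta$, then $a_\eta$ lies above $M^{\gamma_\xi}$.
\item[(c)] If $\xi<\eta$, then $s_\eta$ and $s_\xi\rest I_\eta$ have the same type over $M_{a_\xi}$.
\end{enumerate}
All subintervals of $I_0$ belong to $M_{a_0}$. So (a) is a property of the type of $s_\xi$ over $M_{a_0}$, and the equality of types in (c) is preserved by restriction to subintervals. It follows that for a limit $\eta\leq\zeta$,
\[ p_\eta=\bigcup_{\xi<\eta}\tp(s_\xi\rest I_\eta/M_{a_\xi}) \]
is a complete type over $\bigcup_{\xi<\eta}M^{\gamma_\xi}$. It says that all values of the function lie above this model. We will define $\Phi(\overline{M})$ so that it realizes $p_\zeta$.

The function $s_0$ exists by reflection, replacement and recursive saturation. Given $s_\xi$, the least value of $s_\xi\rest I_{\xi+1}$ is a correct ordinal above $a_\xi$. By item \emph{4} of Lemma~\ref{basic}, some $s_{\xi+1}\in M^{\gamma_{\xi+1}}$ has the same type over $M_{a_\xi}$ and has its least value above $M^{\gamma_\xi}$. If $\eta<\zeta$ is a limit, then by $(\dagger)$ the model $M^{\gamma_\eta}$ realizes $p_\eta$, and we let $s_\eta$ be a realization. In all cases (a), (b) and (c) are preserved.

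Now let $I=[i_\zeta,l_\zeta+1]$, which is contained in $I_\xi$ for every $\xi<\zeta$. The complete type $\bigcup_{\xi<\zeta}\tp(s_\xi\rest I/M_{a_\xi})$ over $M$ is locally realized, so a realization $s$ generates some $N\succ_e M$. The ordinal $c=s(l_\zeta+1)$ is correct in $N$, and $s\rest I_\zeta$ is a realization of $p_\zeta$ in $N_c\smallsetminus M$. By item \emph{2} of Lemma~\ref{step}, $M$ has a $\beta$-step which realizes $p_\zeta$. This is $\Phi(\overline{M})$.

\emph{Case 2}. $n>0$.

Let $\Psi$ be given by the induction hypothesis for $(n-1,\tau^+)$-chains. We construct such a chain $\overline{K}=(K^\gamma:\gamma\in D)$, obeying $\Psi$ and consisting of models of $\Theta$, so that:
\begin{enumerate}
\item[(d)] $K^\gamma\prec_e K'$ for some recursively saturated $K'$ with $K'\rest\tau\preceq_e M^\gamma$.
\item[(e)] If $\delta<\gamma$ are in $D$, the universe of $K^\gamma$ contains $M^\delta$.
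\end{enumerate}
By (d) and (e), $\bigcup\overline{K}$ will be an expansion of $M$, and we define $\Phi(\overline{M})$ as follows. If $\beta$ is $(n-1)$-Mahlo, we use that $\bigcup\overline{K}\models\Theta$ and take a $\beta$-step of $M$ from item \emph{1} of Lemma~\ref{expand}. Otherwise $\Psi(\overline{K})$ is defined and has countable cofinality, so it has a $\beta$-step by item \emph{1} of Lemma~\ref{step}. We then let $\Phi(\overline{M})$ be the $\tau$-reduct of this $\beta$-step of $\Psi(\overline{K})$. In both cases we get a $\beta$-step of $M$.

It remains to construct $\overline{K}$. If $\gamma\in D$ is a limit point of $D$, it is not $(n-1)$-Mahlo, and we put $K^\gamma=\Psi(\overline{K}\rest\gamma)$. By $(\dagger)$, $M^\gamma$ is the reduct of a $\gamma$-step of $K^\gamma$, which gives (d). Condition (e) is clear.

Suppose that $\gamma$ is not a limit point of $D$, and let $\delta$ be its predecessor in $D$ if there is one. Choose an ordinal $d\in M^\gamma$ above some witnesses of $\gamma$-wideness and above $M^\delta$. Then choose a correct $c>d$ and a coded expansion $K'$ of $(M^\gamma)_c$ which satisfies $T_{n-1}(\tau^+)\cup\Theta$, with $K^\delta\prec_e K'$ if $\delta$ exists. For $\gamma=\min D$ this is item \emph{2} of Lemma~\ref{expand}, and otherwise it is item \emph{3} together with (d) for $\delta$. Being coded, $K'$ is recursively saturated. Let $b>d$ be correct in $K'$ and put $K^\gamma=K'_b$. This model is recursively saturated and $\gamma$-wide, it satisfies (d) and (e), and $K^\delta\prec_e K^\gamma$.
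\end{proof}

We call a model $N$ of set theory \emph{$\lambda$-like} if $|N|=\lambda$ and $|N_a|<\lambda$ for all $a$. Since $\lambda$ is regular, a subset of such a model has cardinality less than $\lambda$ if and only if it is contained in some $N_a$.

\begin{cor}\label{like} Assume that $\lambda$ is not $(n+1)$-Mahlo and carries a $k$-square for every $k\leq n$. Then every recursively saturated $M\models T_n(\tau)$ of countable cofinality and of cardinality less than $\lambda$ has a $\lambda$-like extension $N\succ_e M$.
\end{cor}
\begin{proof}
We may assume $M\in V_\lambda$. Take a club $C\subseteq\Lambda$ without $n$-Mahlo cardinals. Starting from $M$, define $M^\gamma$ for $\gamma\in C$ by taking $\gamma$-steps, given by Theorem~\ref{rule} at the limit points of $C$ and by item \emph{1} of Lemma~\ref{step} at the other points. Let $N$ be the union.
\end{proof}

\section{Completeness and transfer}

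\begin{defi} The \emph{degree} $\deg(\kappa)$ of a regular uncountable cardinal is $-1$ if $\kappa$ is not inaccessible, $n$ if $\kappa$ is $n$-Mahlo but not $(n+1)$-Mahlo, and $\omega$ if $\kappa$ is $n$-Mahlo for all $n<\omega$.
\end{defi}

We collect the classical results. Several of them were stated for $\kappa$-like orderings, which by Fuhrken's reduction~\cite{Fuh64} amounts to the same thing. An exposition can be found in~\cite{Sch85}.

\begin{fact}\label{known} Let $\kappa,\lambda$ be uncountable.
\begin{enumerate}
\item $\Val(\aleph_1)$ is recursively enumerable, and $\kappa\to\aleph_1$ for regular $\kappa$ \cite{Fuh64,Vau64}.
\item If $V=L$, then $\aleph_1\to\lambda$ for every successor $\lambda$ \cite{Cha65,Jen72}.
\item If $\kappa$ is a strong limit and $\lambda$ is singular, then $\kappa\to\lambda$. If $\kappa$ is a singular strong limit, $\Val(\kappa)$ is recursively enumerable \cite{Kei68}.
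\item If $\deg(\kappa)=\omega$, then $\kappa\to\lambda$ for all $\lambda$, and $\Val(\kappa)$ is recursively enumerable \cite{SS72}.
\item For each $n$ there is a sentence which, for inaccessible $\kappa$, has a $\kappa$-model if and only if $\deg(\kappa)\leq n$ \cite{Sch72}.
\item There is a sentence which has a $\kappa$-model exactly when $\kappa$ is a successor, and one which has a $\kappa$-model exactly when $\kappa$ is singular.
\end{enumerate}
\end{fact}

These facts give no transfer from an inaccessible cardinal of finite degree to another inaccessible cardinal, and no enumeration of its valid sentences. To fill this gap we need squares in $L$. For a singular limit ordinal $\beta$, let $J(\beta)$ be the first level $J_\eta$, with $\eta\geq\beta$, over which a cofinal map from a bounded subset of $\beta$ into $\beta$ is definable.

\begin{fact}\label{global} If $V=L$, there are clubs $C_\beta\subseteq\beta$, for all singular limit ordinals $\beta$, such that:
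\begin{enumerate}
\item $\otp(C_\beta)<\beta$.
\item If $\gamma<\beta$ is a limit point of $C_\beta$, then $\gamma$ is singular and $C_\gamma=C_\beta\cap\gamma$.
\item If $\beta$ is a cardinal of uncountable cofinality, then for all sufficiently large cardinals $\gamma<\beta$ which are limit points of $C_\beta$ and satisfy $\gamma\in J(\gamma)$, there is a $\Sigma_0$-elementary $\pi:J(\gamma)\to J(\beta)$ with $\pi(\gamma)=\beta$.
\end{enumerate}
\end{fact}

This is Jensen's global square sequence, see \cite[Section 5]{Jen72} or \cite[Section VI.6]{Dev84}. Item \emph{3} is established there in the course of proving item \emph{2}: the limit points $\gamma$ are the traces on $\beta$ of an increasing chain of hulls with union $J(\beta)$, and the hull with trace $\gamma$ collapses to $J(\gamma)$. We do not need item \emph{3} for cardinals of degree $0$. The division into two cases in the next proof follows the pattern of \cite[Section 6]{Jen72}.

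\begin{lemma}\label{squares} If $V=L$, every inaccessible $\lambda$ carries a $k$-square for every $k$.
\end{lemma}
\begin{proof}
Suppose first that $k=0$, and let $\beta\in\Lambda$ be singular. If $C_\beta\cap\Lambda$ is bounded in $\beta$, put $S_\beta=\emptyset$. Otherwise let $(\sigma_\xi:\xi<\zeta)$ enumerate it. Put $\alpha_0=\sigma_0$, and $\alpha_{j+1}=\sigma_{\alpha_j+1}$ as long as $\alpha_j<\zeta$. If this strictly increasing sequence were infinite, its supremum $\alpha$ would satisfy $\otp(C_\alpha)\geq\alpha$. So it has a last term $\alpha_j\geq\zeta$, and we put $S_\beta=(C_\beta\cap\Lambda)\smallsetminus\alpha_j$. Then $\otp(S_\beta)\leq\min S_\beta$. A limit point of $S_\beta$ produces the same $\alpha_0,\ldots,\alpha_j$, which gives coherence.

Now let $k>0$. Call $\eta>\beta$ a \emph{witness} for $\beta\in\Lambda$ if $L_\eta$ satisfies $\mathrm{ZF}^-$ and the statement that $\beta$ is regular and has a club without $(k-1)$-Mahlo cardinals. Since $L_\beta$ contains all bounded subsets of $\beta$, the $(k-1)$-Mahlo cardinals below $\beta$ are computed correctly in $L_\eta$. Let $A$ be the set of all $\beta\in\Lambda$ which have a witness. No member of $A$ is $k$-Mahlo, and every inaccessible $\beta$ which is not $k$-Mahlo has the witness $\beta^+$.

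For $\beta\in A$, let $\eta$ be its least witness, let $H(\gamma)$ be the Skolem hull of $\gamma\cup\{\beta\}$ in $L_\eta$, and put
\[ S_\beta=\{\gamma\in\Lambda\cap\beta: H(\gamma)\cap\beta=\gamma\}. \]
This set is closed. As $\beta$ is regular in $L_\eta$, the values below $\beta$ which a single Skolem function takes on $\gamma\cup\{\beta\}$ are bounded in $\beta$. Hence $S_\beta$ is unbounded if $\cf(\beta)>\omega$. Let $\gamma\in S_\beta$. By condensation $H(\gamma)$ collapses to some $L_{\eta'}$, with $\beta$ going to $\gamma$. Then $\eta'$ is a witness for $\gamma$, and it is the least one, because $L_\eta$ says that $\beta$ has no witness. Therefore $\gamma\in A$ and $S_\gamma=S_\beta\cap\gamma$. Moreover $H(\gamma)$ contains a club of $\beta$ without $(k-1)$-Mahlo cardinals. This club is unbounded in $\gamma$, so $\gamma$ belongs to it and is not $(k-1)$-Mahlo.

For singular $\beta\in\Lambda\smallsetminus A$, let $\alpha$ be the supremum of the limit points of $C_\beta$ which lie in $A$, and put $S_\beta=(C_\beta\cap\Lambda)\smallsetminus(\alpha+1)$. A limit point $\gamma<\beta$ of $S_\beta$ is singular, is not in $A$, and produces the same $\alpha$, so $S_\gamma=S_\beta\cap\gamma$. It remains to see that $\alpha<\beta$ if $\cf(\beta)>\omega$. If $\eta'$ is a witness for a singular $\gamma$, then no singularizing map for $\gamma$ is definable over $L_{\eta'}$, and so $L_{\eta'}\in J(\gamma)$. If $\alpha=\beta$, we can therefore apply item \emph{3} of Facts~\ref{global} to some $\gamma\in A$. Then $\pi(L_{\eta'})$ is a transitive set which satisfies about $\beta$ every formula that $L_{\eta'}$ satisfies about $\gamma$. It is thus $L_\eta$ for a witness $\eta$ for $\beta$, contrary to $\beta\notin A$.
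\end{proof}

\begin{defi} Let $\tau_0=\{\in,\lhd,P\}$, with $P$ binary. Take a constant $c$, and a constant $c_U$ for each predicate $U$ of $L(Q)$. The first-order translation $\varphi^*$ of an $L(Q)$-sentence $\varphi$ is obtained as follows. Replace $U(\overline{x})$ by $P(c_U,\langle\overline{x}\rangle)$, relativize all quantifiers to the class $\{x:P(c,x)\}$, read $Qx$ as ``there is a proper class of $x$'', and add the conjunct $\exists x\,P(c,x)$. We write $\Sigma^*=\{\varphi^*:\varphi\in\Sigma\}$.
\end{defi}

\begin{prop}\label{complete} Let $\Sigma$ be a set of $L(Q)$-sentences.
\begin{enumerate}
\item If $\kappa$ is $n$-Mahlo and every finite subset of $\Sigma$ has a $\kappa$-model, then $T_n(\tau_0)\cup\Sigma^*$ is consistent.
\item Let $\lambda>|\Sigma|$ be an inaccessible cardinal which is not $(n+1)$-Mahlo and carries a $k$-square for every $k\leq n$. If $T_n(\tau_0)\cup\Sigma^*$ is consistent, then $\Sigma$ has a $\lambda$-model.
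\end{enumerate}
\end{prop}
\begin{proof}
\emph{1}. We may assume that $\Sigma$ is finite. By the downward L\"owenheim-Skolem theorem it has a $\kappa$-model whose universe is a subset of $\kappa$. Interpret the constants by distinct natural numbers and code this model by a relation $P$ on $V_\kappa$. A subset of $V_\kappa$ is an element of $V_\kappa$ if and only if it has fewer than $\kappa$ elements. So with a suitable $\lhd$ we get a model of $T_n(\tau_0)\cup\Sigma^*$.

\emph{2}. By reflection and compactness, the theory has a model with a nonstandard natural number and with correct ordinals $d_0<d_1<\cdots$ such that all the constants lie in $V_{d_0}$. The definable closure $M$ of these elements and the constants has cardinality less than $\lambda$, and the $d_k$ are cofinal in it. Its $\tau_0$-reduct is recursively saturated by Lemma~\ref{basic}, so by Corollary~\ref{like} there is a $\lambda$-like $N\succ_e M$. A definable class of $N$ is proper if and only if it has $\lambda$ elements. Hence the structure coded by $P$ in $N$ is a $\lambda$-model of $\Sigma$.
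\end{proof}

\begin{cor}\label{main} Assume $V=L$, and let $\kappa,\lambda$ be uncountable cardinals.
\begin{enumerate}
\item If $\kappa$ is inaccessible of degree $n<\omega$, then $\varphi$ has a $\kappa$-model if and only if $T_n(\tau_0)\cup\{\varphi^*\}$ is consistent.
\item $\Val(\kappa)$ is recursively enumerable.
\item $\kappa\to\lambda$ if and only if one of the following holds:
\begin{enumerate}
\item $\kappa$ and $\lambda$ are regular and $\deg(\lambda)\leq\deg(\kappa)$, or
\item $\kappa$ is a limit cardinal and $\lambda$ is singular.
\end{enumerate}
\end{enumerate}
\end{cor}
\begin{proof}
Lemma~\ref{squares} and Proposition~\ref{complete} give \emph{1}. They also give $\kappa\to\lambda$ whenever $0\leq\deg(\lambda)\leq\deg(\kappa)<\omega$. Since $T_n(\tau_0)$ is recursive, \emph{1} implies \emph{2} for inaccessible cardinals of finite degree. All the other cases of \emph{2} and \emph{3} follow from GCH and Facts~\ref{known}.
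\end{proof}

We now show that the squares cannot simply be dispensed with. There is a theory which forces the cuts of large cofinality in any $\lambda$-like model to behave like the points of a true square sequence.

\begin{defi} Let $\tau_\Box$ consist of $\in$, $\lhd$ and predicates for two functions $y\mapsto C_y$ and $h$ on the ordinals. The theory $T_\Box$ consists of $\ZFC(\tau_\Box)$ and the following axioms:
\begin{enumerate}
\item $C_{y+1}=\{y\}$, and $C_y$ is a club of $y$ for limit $y$.
\item If $z<y$ is a limit point of $C_y$, then $C_z=C_y\cap z$.
\item $h$ takes ordinal values, and $\otp(C_y)\leq h(\min C_y)$ for limit $y$.
\end{enumerate}
\end{defi}

\begin{prop}\label{nonreflect} Let $\lambda$ be inaccessible and let $M\models T_\Box$ be $\lambda$-like. Let $\mu$ be the cardinality of the set of natural numbers of $M$. Then there is a stationary set $Z\subseteq\{\beta<\lambda:\cf(\beta)=\mu^+\}$ which does not reflect.
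\end{prop}
\begin{proof}
Fix an increasing cofinal sequence $(o_\alpha:\alpha<\lambda)$ of ordinals of $M$. For limit $\beta$, let $O_\beta$ be the set of ordinals of $M$ lying below some $o_\alpha$ with $\alpha<\beta$. A \emph{thread} at $\beta$ is a cofinal subset of $O_\beta$ of the form $C_y\cap O_\beta$.

\emph{Claim 1}. If $\cf(\beta)>\mu$, there is a thread at $\beta$.

\emph{Proof of Claim 1}. We use Todorcevic's walks~\cite{Tod87} inside $M$. For $x\in O_\beta$, let $y_0(x)=o_\beta$ and $y_{j+1}(x)=\min(C_{y_j(x)}\smallsetminus x)$, until $x$ is reached. For $x<x'$, let $j(x,x')$ be the last index up to which the two walks agree. It is a natural number of $M$. If $x<x'<x''$, then $j(x,x'')$ is at most $j(x,x')$ and at most $j(x',x'')$. A monotone function on $O_\beta$ with at most $\mu$ values is eventually constant. So $j(x,x')$ decreases to an eventual value $j(x)$, and $j(x)$ increases to an eventual value $j$. For all large $x$ the ordinal $y_j(x)$ is then the same, say $y$, and $y\notin O_\beta$. For each large $x$ there is $x'\in O_\beta$ above it with $j(x,x')=j$, and then $C_y$ meets $[x,x')$. This proves the claim.

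\emph{Claim 2}. If $\cf(\beta)>\mu$, the thread at $\beta$ is unique.

\emph{Proof of Claim 2}. Let $C_y$ and $C_{y'}$ be cofinal in $O_\beta$, and let $x_0\in O_\beta$. Define in $M$ a sequence $(x_i)$ by passing alternately to the next element of $C_y$ and of $C_{y'}$, for as many natural numbers $i$ as possible. At most $\mu$ terms lie in $O_\beta$, so these have a bound $b\in O_\beta$. The set of $i$ with $x_i\in O_\beta$ is then the definable set $\{i:x_i\leq b\}$. It is closed under successor, so it contains all natural numbers of $M$. The supremum $z\leq b$ of the sequence is a limit point of both clubs, whence $C_y\cap z=C_z=C_{y'}\cap z$. As $x_0$ was arbitrary, the claim follows.

Let $X_\beta=C_y\cap O_\beta$ be the thread at $\beta$, and let $Y_\beta=\{\otp(C_y\cap x):x\in O_\beta\}$, where order types are computed in $M$. This set depends only on $X_\beta$, and its elements are at most $h(\min X_\beta)$. By Fodor's lemma and the inaccessibility of $\lambda$, both $\min X_\beta$ and $Y_\beta$ are constant on some stationary set $Z$ of ordinals of cofinality $\mu^+$.

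Suppose that $Z\cap\delta$ is stationary in some $\delta<\lambda$ of uncountable cofinality. Then $\cf(\delta)>\mu$, and $X_\delta$ is cofinal in $O_\beta$ for a club of $\beta<\delta$. Take two members $\beta<\beta'$ of $Z$ in this club. By Claim 2, $X_\beta$ and $X_{\beta'}$ are distinct initial segments of $X_\delta$. Hence $Y_\beta\neq Y_{\beta'}$, a contradiction.
\end{proof}

\begin{cor}\label{failure} If there is an inaccessible limit of strongly compact cardinals, then in some forcing extension $\kappa\not\to\lambda$, where $\kappa$ is the first inaccessible cardinal and $\lambda$ is another inaccessible cardinal which is not Mahlo.
\end{cor}
\begin{proof}
Let $\lambda$ be the least inaccessible limit of strongly compact cardinals. It is not Mahlo. Let $\kappa$ be the first inaccessible cardinal, and let $h$ enumerate the uncountable strong limit cardinals below $\kappa$. These are singular, so for every limit $\delta<\kappa$ we have $\cf(\delta)\leq h(\xi)$ for all large $\xi<\delta$.

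We use the standard forcing which adds a square by initial segments. A condition is a sequence $(C_\xi:\xi\leq\delta)$, with \emph{top} $\delta<\kappa$, which satisfies the three axioms of $T_\Box$ for this $h$. Conditions are ordered by end extension. Consider successive extensions with continuously increasing tops $\delta_i$. Any limit stage $i\leq h(\delta_0)$ can be passed by putting $C_{\delta_i}=\{\delta_j:j<i\}$, provided the same was done at the earlier limit stages. This shows, by induction on $\delta$, that every condition extends to one with any prescribed larger top $\delta<\kappa$. It then also shows that the forcing adds no sequences of ordinals of length less than $\kappa$. So in the extension $\kappa$ is still the first inaccessible cardinal, and $V_\kappa$ expands to a model of $T_\Box$. The forcing has size $\kappa$, so by~\cite{LS67} $\lambda$ is still a non-Mahlo inaccessible limit of strongly compact cardinals.

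Work in the extension. Let $Z\subseteq\lambda$ be a stationary set of ordinals of a fixed cofinality $\nu$. We recall Solovay's argument that $Z$ reflects. A strongly compact cardinal between $\nu$ and $\lambda$ gives an elementary embedding $j$ with critical point above $\nu$ and with $\sup j[\lambda]<j(\lambda)$. Since $j$ is continuous at the points of $Z$, the set $j[Z]$ is stationary in $\sup j[\lambda]$. Thus $j(Z)$ reflects, and so does $Z$.

By Proposition~\ref{nonreflect}, $T_\Box$ has no $\lambda$-like model. Only finitely many of its axioms were used in the proof. Their conjunction with $Qx\,(x=x)$ and $\forall y\,\neg Qx\,(x\in y)$ has a $\kappa$-model and no $\lambda$-model.
\end{proof}

\begin{remark} By Corollaries~\ref{main} and~\ref{failure}, transfer between non-Mahlo inaccessible cardinals is independent of ZFC, granted the consistency of the large cardinals used. We do not know whether ZFC alone proves that $\Val(\kappa)$ is recursively enumerable for every inaccessible $\kappa$. By Proposition~\ref{complete}, a counterexample of degree $n$ would have to lack a $k$-square for some $k\leq n$.
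\end{remark}

\end{document}
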